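# Continuous Phase Transition for the Stochastic Sandpile and Activated Random Walk on $\mathbb Z^d$, $d\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the phase transition of the Stochastic Sandpile Model is continuous in every dimension $d\ge 2$: the long-run density of activity is zero at the critical density, and tends to zero as the density decreases to it. The same holds for Activated Random Walk at every sleep rate.

## 1. Introduction

Bak, Tang and Wiesenfeld [3] proposed sandpiles as systems that reach a critical state without tuning. The accepted explanation [8] is that slow driving and dissipation hold a sandpile at the transition point of a conservative system in infinite volume. This accounts for critical behavior only if that transition is continuous. If the activity jumps, the same mechanism is expected to produce bistability instead [10]. We prove continuity, in dimensions $d\ge2$, for the two standard stochastic models.

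In the Stochastic Sandpile Model (SSM), every site of $\mathbb Z^d$ holding at least two particles topples at rate 1, sending two particles to independent uniform neighbors. In Activated Random Walk (ARW), active particles perform independent rate-1 simple random walks. A particle that is alone falls asleep at rate $\lambda\in(0,\infty)$, and it wakes when another particle arrives.

Started from i.i.d. Poisson($\mu$) active particles, each model fixates locally if $\mu<\mu_c$ and stays active if $\mu>\mu_c$ [18]. Most rigorous work concerns the location of $\mu_c$. It is positive [18, 20]. Hoffman, Hu, Richey and Rizzolo [11] proved $\mu_c<1$ for the SSM on $\mathbb Z$, and Campailla, Forien and Taggi [7] extended this to all dimensions; see [2] for ARW. For ARW on $\mathbb Z$, the critical density is also that of the driven-dissipative stationary state [12], which is studied further in [13].

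These results do not say how much activity there is at $\mu_c$ or just above it. Simulations indicate a continuous transition [9], and the vanishing of activity at $\mu_c$ is among the predictions in [17]. Let $a_t$ be the density at time $t$ of unstable sites (SSM) or of active particles (ARW). The *activity* of a translation-invariant starting distribution is
$$\limsup_{t\to\infty}\frac1t\int_0^ta_s\,ds .$$

**Theorem 1.1.** *Let $d\ge2$, and consider the SSM, or ARW with any $\lambda\in(0,\infty)$. For every $\epsilon>0$ there is $\sigma>0$ such that every translation-ergodic starting distribution of density at most $\mu_c+\sigma$ has activity at most $\epsilon$.*

In particular the activity is zero at $\mu_c$, and every translation-ergodic stationary distribution of density at most $\mu_c$ is concentrated on absorbing configurations. This is the counterpart for these models of the Bezuidenhout–Grimmett theorem [4] on the critical contact process. The theorem concerns time averages and gives no rate. The proof does not cover $d=1$, because Lemmata 3.1 and 6.2 need the Green's function to grow slowly.

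We view the odometer as an elastic interface moving through a random medium, a picture from the physics literature [15, 16]. Half-topplings and forced moves come from [18]. The idea of sweeping one configuration underneath another comes from [19], and randomizing parities by bounces along an edge is adapted from [11]. Finite-size criteria for interfaces appear in [6]. Our use of occasional delays to lower a maximal speed follows an idea of Blondel, Hilário and Teixeira [5] for random walks. The dichotomy between fluctuation and improved flatness in Section 7 is in the spirit of elliptic homogenization [1]. The main new ingredient is an estimate that holds exactly at the threshold: stable configurations able to stall the dynamics occur at arbitrarily large scales, with probability bounded below.

## 2. Setup and outline

### 2.1. Site-wise representation

We treat both models together. A *state* is a pair $(\eta,\omega)$ of particle counts $\eta:\mathbb Z^d\to\mathbb Z$ and *bits* $\omega:\mathbb Z^d\to\{0,1\}$. Negative counts are allowed. A site $x$ is *unstable* if $\eta(x)+\omega(x)\ge2$.

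Each site has a stack of i.i.d. instructions. A *move* at $x$ uses the first unused instruction, which sends one particle to a uniform neighbor and updates $\omega(x)$.

- For the SSM the bit is flipped. Moves are then the half-topplings of [11, 18], and the model starts from $\omega\equiv0$. Let $\nu$ be the law of i.i.d. fair bits.
- For ARW the instruction resets the bit to 1 with probability $1/(1+\lambda)$ and to 0 otherwise, independently of the direction. Bit 0 means that a lone particle at $x$ sleeps rather than jumps. Let $\nu$ be the corresponding product law. Initial bits have law $\nu$, except that sleeping particles get bit 0.

A move is *legal* if its site is unstable. We also use *forced* moves, which need not be legal. An *odometer* $u\ge0$ counts moves, and the counts after $u$ are denoted $\eta+X(u)$. We say that $u$ *stabilizes* $V$ if every site of $V$ is stable after $u$.

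For finite $V$, let $u_V$ be the odometer obtained by making legal moves in $V$ until none is possible. By [18, Lemma 4], a Poisson starting configuration fixates a.s. if and only if $\lim_{V\uparrow\mathbb Z^d}u_V$ is a.s. finite. In that case the limit stabilizes $\mathbb Z^d$.

The *dynamics in a finite set* $\Lambda$ is driven by independent Poisson clocks at the sites of $\Lambda$.

- For the SSM each site has one clock of rate 1. If it rings at an unstable site, the site moves once or twice, so that its bit ends at 0.
- For ARW each site $x$ has clocks $(x,i)$, $i\ge1$, of rate $1+\lambda$. A ring of $(x,i)$ causes a move if $x$ is unstable and $\eta(x)\ge i$.

All these moves are legal. Write $u_t$ for the odometer at time $t$. For ARW this dynamics is faster than the true one, which ignores each ring at a multiply occupied site with probability $\lambda/(1+\lambda)$.

Let $\partial V$ be the outer boundary of $V$, and let $\bar V=V\cup\partial V$.

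**Lemma 2.1.**

1. *If $U$ stabilizes $B\subset V$ and $u_V\le U$ on $\partial B$, then $u_V\le U$ on $B$.*
2. *If $U$ stabilizes $B$ and $u_s\le U$ on $B$, then after time $s$ no site of $B$ exceeds $U$ before one of its neighbors has.*
3. *Take two copies of the dynamics with the same initial bits, instructions and clocks. Suppose that they start from $\eta\le\eta'$ after forced odometers $u_0\le u_0'$, and that the first may ignore some rings. Then $u_t\le u'_t$ on $V$ for as long as this holds on $\partial V$.*

*Proof.* Suppose $u\le u'$ at the neighbors of $x$ and $u(x)=u'(x)$. Then after $u'$ the site $x$ has the same bit as after $u$, and at least as many particles. This rules out a first violation in each statement. In (3) for the SSM there is one more case: $u'(x)=u(x)+1$ and the first copy moves twice. Then the second copy has bit 1 and at least one particle at $x$, so it moves too. ∎

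A sequence of moves is *adapted* if each site is chosen without looking at unused instructions. After an adapted sequence, the unused instructions are i.i.d. and independent of the past.

### 2.2. Heights

Let $\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$, so that $\Delta|x|^2=1$. Let $\|f\|$ be the supremum norm. For finite $V$, let $G_Vf$ vanish off $V$ and solve $-\Delta G_Vf=f$ on $V$. Let $\mathsf H_Vg$ be the harmonic extension of $g$ from $\partial V$. Thus $h=\mathsf H_Vh-G_V\Delta h$.

A *cube of side $L$* is a translate of $\{1,\dots,L\}^d$, and $\Lambda_L=[-L,L]^d\cap\mathbb Z^d$. For cubes $B\subset V$ of sides $\ell\le L$, standard estimates [14] give
$$G_V1_B\le C\ell^2\log(2L/\ell),\qquad |G_Vf(x)-G_Vf(y)|\le CL\|f\|\quad(x\sim y).\tag{2.1}$$
The second bound is the interior gradient estimate, applied after odd reflection in the faces.

For an odometer $u$, define the *noise* $Z_V(u)=G_V(X(u)-\Delta u)$. Then
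$$X(u)=\Delta\big(u-Z_V(u)\big)\quad\text{on }V.\tag{2.2}$$
If $\eta=\rho+\Delta h$, we think of $h$ as the height of an interface. Up to noise, moves raise the height by $u$. The interface is convex where the density exceeds $\rho$.

### 2.3. Outline

Section 3 shows that forced moves can turn one interface into any higher one. It then defines a threshold $\rho_*$ and states two static results: the inequality $\mu_c\le\rho_*$, and the barrier estimate at $\rho_*$.

Section 4 studies upper bounds on the speed of the interface. Given any such bound, barriers delay the interface, and the bound itself prevents it from catching up. This gives a better bound, so the best bound just above $\rho_*$ is zero. Section 5 deduces Theorem 1.1. The two static results are proved in Sections 6 and 7.

## 3. Forced moves and barriers

### 3.1. Toppling procedures

In this subsection $M$ is large, and $V$ is a cube whose side is at most a fixed power of $M$. Put $\kappa(M)=\exp(-M^{1/6})$.

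**Lemma 3.1.** *For any adapted sequence, with probability at least $1-\kappa(M)$, every odometer $u\le 2M$ in the sequence satisfies $\|Z_V(u)\|\le M^{3/5}$.*

*Proof.* Fix $z\in V$. A move at $x$ changes $Z_V(u)(z)$ by a centered amount bounded by $c_x=2\max_{y\sim x}|G_V(z,y)-G_V(z,x)|$. Summation by parts gives $\sum_xc_x^2\le CG_V(z,z)\le C\log M$. For every real $\theta$,
$$\exp\Big(\theta Z_V(u)(z)-\tfrac12\theta^2\sum_xu(x)c_x^2\Big)$$
is a supermartingale. So the failure probability is at most $2|V|\exp(-cM^{1/5}/\log M)$. ∎

**Lemma 3.2.** *From any state there is an adapted odometer $R$ with $X(R)=0$ on $V$, together with $\omega'\sim\nu$ independent of the unused instructions, such that the following holds with probability at least $1-C\kappa(M)$. We have $R\le CM^{3/5}$, and the bits on $V$ after $R$ are $\omega'$.*

*Proof.* Let $V^+$ be $V$ enlarged by one layer, and let $s=\lceil M^{3/5}\rceil$. Make $s$ moves at each site of $\partial V^+$. Whenever a particle enters $V^+$, move it until it leaves. Throughout the procedure $X(R)\ge0$ on $V^+$. By (2.2) and the maximum principle, $R\le s+\|Z_{V^+}(R)\|$, and Lemma 3.1 gives the bound on $R$.

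The particles follow independent random walks, whose expected total number of visits to $x\in V$ is $s$. Hence the number $N_x$ of walks that visit $x$ is a sum of independent indicators with mean $s/G_{V^+}(x,x)\ge cs/\log M$. For ARW it suffices that $N_x\ge1$ for all $x\in V$.

For the SSM, fix $x$. In each walk that visits $x$, erase the consecutive round trips $x\to x+e_1\to x$ that immediately follow its first visit. Given the erased paths, the numbers of round trips are i.i.d. geometric. The parity of their sum therefore has bias $\theta^{N_x}$, for a constant $\theta<1$. So flipping $R\bmod2$ at $x$ and $x+e_1$ changes its law by at most $\exp(-cs/\log M)$ in total variation. These $|V|$ flips generate $\{0,1\}^V$. Thus the bits on $V$ are within $|V|\exp(-cs/\log M)$ of uniform. ∎

**Lemma 3.3 (conversion).** *Let $(\eta,\omega)$ be any state. Suppose that $\eta':V\to\mathbb Z$ and $f:\bar V\to[0,M]$ satisfy $\eta+\Delta f\le\eta'$ on $V$. Then there is a coupling with the stabilizing odometer $u'$ in $V$ of $\eta'$, with bits of law $\nu$, such that with probability at least $1-C\kappa(M)$ some odometer $U$ stabilizes $V$ for $(\eta,\omega)$ and satisfies*
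$$f\le U\le f+u'+CM^{3/5}\quad\text{on }\bar V.$$

*Proof.* First force the odometer $\lceil f\rceil$. The counts are now at most $\eta'+\Delta\zeta$, where $\zeta=\lceil f\rceil-f-Z_V(\lceil f\rceil)$.

Second, move sites of $V$ whose count exceeds $\eta'$, until there are none. Let $R$ be the odometer at any point of this stage. Where $R>0$ the count is at least $\eta'$, so $R-Z_V(R)+\zeta$ is subharmonic there. Hence $R\le2\|Z_V(R)\|+2\|\zeta\|$. By Lemma 3.1 the stage ends with $R\le CM^{3/5}$.

Third, apply Lemma 3.2. Finally, add the odometer $u'$ of $(\eta',\omega')$, computed from the unused instructions. ∎

**Lemma 3.4.** *If $\|G_V(\eta-1)\|\le M$, then $u_V\ge G_V(\eta-1)-2M^{3/5}$ with probability at least $1-\kappa(M)$.*

*Proof.* Make legal moves in $V$ for as long as possible, allowing at most $\lceil M\rceil$ per site. Call the result $u\le u_V$. The function $F=u-Z_V(u)-G_V(\eta-1)$ is superharmonic at stable sites. At all other sites of $\bar V$ it is at least $-\|Z_V(u)\|$. So $F\ge-\|Z_V(u)\|$ everywhere, and Lemma 3.1 applies. ∎

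### 3.2. The barrier estimate

Let $V$ be a cube of side $L$. Given $\rho$ and $b\ge0$, define the integer configuration
$$\eta_L^{\rho,b}=-2d\,\Delta\Big(1_V\Big\lfloor \frac{b+\rho G_V1}{2d}\Big\rfloor\Big)\quad\text{on }V.$$
Its potential $\psi^{\rho,b}=G_V(\eta_L^{\rho,b}-\rho)$ is within $2d$ of $b$ on $V$. So it represents a flat interface at density $\rho$ whose boundary has been raised by $b$. Let $u_L^{\rho,b}$ be its stabilizing odometer, with bits of law $\nu$. Put
$$p^-(\rho,L,a)=\sup_{b\ge a}\mathbb P\big(\min_Vu_L^{\rho,2b}\le b\big),\qquad p^+(\rho,L,a)=\mathbb P\big(\max_Vu_L^{\rho,0}\ge a\big).$$
These measure *dips*, where the interface stops below its boundary, and *peaks*, where it rises above it.

Lemma 3.4, and Lemma 3.3 with $\eta'=0$ and $f=G_V\eta+\|G_V\eta\|$, give
$$p^\pm(\rho,L,a)\le C\kappa(a)\qquad(|\rho|\le1,\ a\ge CL^2).\tag{3.1}$$

A *scale* is a power of the large even integer $K=K(d)$ fixed in Lemma 6.2. Call $\rho$ *overloaded* if there are $\rho_L\to\rho$ with $p^-(\rho_L,L,L)\le\exp(-L^{1/40})$ for all large scales $L$. By Lemma 3.4, the density 1 is overloaded. Let $\rho_*\le1$ be the infimum of the overloaded densities.

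**Proposition 3.5.** $\mu_c\le\rho_*$.

**Proposition 3.6 (barrier estimate).** *At least one of the following holds.*

**(A)** *There is $c>0$ such that $p^+(\rho_*,\ell,\ell^{0.27})\le\exp(-\ell^c)$ for all large scales $\ell$.*

**(B)** *There are $c_0>0$, an open ball $D\subset(0,1)^d$, and a sequence of pairs $(\ell,b)$ with $\ell\to\infty$ and $c_0\ell^{1/4}\le b=o(\ell^2)$, such that*
$$\mathbb P\big(u_\ell^{\rho_*,2b}\le\tfrac32b\text{ on }\ell D\big)\ge c_0 .$$

## 4. Speed limits

### 4.1. A finite-size criterion

A state is *$(\rho,b)$-light* on $V$ if $\eta\le\rho+\Delta h$ on $V$ for some $h$ with $\|h\|\le b$. For the dynamics in $\Lambda_L$, let
$$q(\rho,v;L,T)=\sup\mathbb P(\max u_T>vT),$$
where the supremum is over all $(\rho,T^{3/4})$-light states. We call $v$ a *speed limit at $\rho$* if $q(\rho,v;T^5,T)\to0$ as $T\to\infty$.

A state that is light on $V$ extends to one that is light on $\mathbb Z^d$: extend $h$ by zero and put $\eta=\lfloor\rho+\Delta h\rfloor$ off $V$. So by Lemma 2.1, the bound $q$ also applies to the dynamics in any subset of a translate of $\Lambda_L$. Throughout this section $T$ is large and $L$ is at most a fixed power of $T$.

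**Lemma 4.1.** *There is a constant $v_0$ with the following properties. If $\eta\le2$, then $\mathbb P(u_T(x)>v_0T/2)\le e^{-\sqrt T}$ for the dynamics in any finite set. Moreover $q(2,v_0;L,T)\le C\kappa(T)$.*

*Proof.* For the SSM the first claim is a Poisson tail bound. For ARW, dropping the requirement that moves be legal only increases $u_T$, and turns the particles into independent walks. Their expected total number of jumps from $x$ is at most $2(1+\lambda)T$. Given that a walk jumps from $x$ at all, its number of such jumps has a geometric tail on the scale $\log T$. The exponential Chebyshev inequality gives the bound $e^{-cT/\log T}$.

For the second claim, use the first two stages of Lemma 3.3 with $f=\|h\|-h$, $\eta'=2$ and $M=T$. They reach $\eta\le2$ with at most $3T^{3/4}$ moves per site. Now apply Lemma 2.1(3). ∎

**Lemma 4.2.** *Let $V$ lie in a translate of $\Lambda_L$. Suppose that $\eta\le\rho+\Delta h$ on $V$ and $-T^{6/5}\le h\le0$ on $\bar V$. Run the dynamics in any finite set. With probability at least $1-q(\rho,v;L,T)-\kappa(T)$, for all $t\le T$,*
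$$h+u_t\le0\text{ on }\partial V\quad\Longrightarrow\quad h+u_t\le vT+1\text{ on }V.$$

*Proof.* Force $\lceil-h\rceil$ on $\bar V$. By (2.2) and Lemma 3.1, the resulting state is $(\rho,T^{3/4})$-light on $V$. Run the dynamics in $V$ from it, and compare using Lemma 2.1(3). ∎

**Lemma 4.3.** *There is $C_1$ such that for $\rho\le2$, $v\le v_0$ and integers $2\le n\le T^{1/6}$,*
$$q\Big(\rho-\frac{C_1T}{L^2},\,v+\frac{2v_0}n;\,n^6L,\,nT\Big)\le Cn^{14d}\big(q(\rho,v;L,T)^2+\kappa(T)\big).$$

*Proof.* Let $V=\Lambda_{n^6L}$, and let $h$ witness lightness, so that $\|h\|\le T^{7/8}$. Divide time into $n$ rounds of length $T$. Put
$$h_i=h+u_{iT}-Z_V(u_{iT}),\qquad k_i=\max_{\bar V}h_i.$$
By Lemma 3.1, we may assume that the noise is at most $T^{3/4}$ for as long as the odometer is at most $3v_0T^{7/6}$.

Fix a smooth $\chi:\mathbb R^d\to[0,1]$ that vanishes on $[-\frac12,\frac12]^d$ and equals 1 off $(-1,1)^d$. Let $\Phi_z(x)=2v_0T\chi((x-z)/L)$, and choose $C_1$ so that $\Delta\Phi_z\le C_1T/L^2$. At time $iT$ the counts are at most $\rho+\Delta(h_i-k_i-\Phi_z)$.

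Condition on the past. Apply Lemma 4.2 to the function $h_i-k_i-\Phi_z$ on $V_z=V\cap(z+\Lambda_L)$, for $Cn^{6d}$ points $z$ such that the sets $z+\Lambda_{L/2}$ cover $V$. If all these applications succeed, then throughout the round
$$h_i+u_t-u_{iT}\le k_i+vT+1\quad\text{on }V.$$
Indeed, suppose a first violation occurs in $z+\Lambda_{L/2}$. The boundary condition for $V_z$ still holds at that time, since $\Phi_z=2v_0T$ on $\partial V_z\cap V$ and nothing moves on $\partial V$. This contradicts the conclusion of Lemma 4.2.

So $k_{i+1}\le k_i+vT+3T^{3/4}$, except with conditional probability $Cn^{6d}(q+\kappa(T))$. Call the exceptional rounds bad. By Lemma 4.1, the same bound with $v_0$ in place of $v$ holds in every round, except with probability $Cn^{6d+1}\kappa(T)$. If at most one round is bad, then $\max u_{nT}\le vnT+2v_0T$. A union bound over pairs of rounds finishes the proof. ∎

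**Lemma 4.4.** *Let $\delta$ be small and $T\ge T_0(\delta)$. Suppose that $\rho\le2$, $L\le T^{10}$ and $q(\rho,v;L,T)\le\delta$. Then $v+C\delta^{1/(100d)}$ is a speed limit at $\rho-2C_1T/L^2$.*

*Proof.* Let $n_k=2^k\lfloor\delta^{-1/(100d)}\rfloor$ and $\delta_k=\delta^{(3/2)^k}$. We may assume $v+5v_0/n_0\le v_0$, since $v_0$ is a speed limit. Starting from $(L,T)$, put $L_{k+1}=n_k^6L_k$ and $T_{k+1}=n_kT_k$.

For small $\delta$ and large $T$ we have, for every $k$,
$$2Cn_k^{14d}\delta_k^2\le\delta_{k+1},\qquad\kappa(T_k)\le\delta_k^2,\qquad n_kn_{k+1}\le T_k^{1/6}.$$
By induction, Lemma 4.3 gives failure probability at most $\delta_k$ at $(L_k,T_k)$. The total loss is at most $2C_1T/L^2$ in density and $4v_0/n_0$ in speed.

For a general time $T'\in[T_{k+1},T_{k+2})$, apply Lemma 4.3 at level $k$ with $n=\lceil T'/T_k\rceil$. As $k\to\infty$ the failure probability tends to zero, $nT_k/T'\to1$, and eventually $L_k\ge(T')^5$. ∎

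### 4.2. Lowering the speed limit

**Proposition 4.5.** *Every $v>0$ is a speed limit at some density greater than $\rho_*$.*

*Proof in case (A).* For a large scale $\ell$, take $T=\ell^{1/3}$, $L=\ell^2$ and $\sigma=3C_1T/L^2$. Run the dynamics in $\Lambda_L$ from a $(\rho_*+\sigma,T^{3/4})$-light state, extended to $\mathbb Z^d$, with witness $h$. Fix $x\in\Lambda_L$ and a cube $B$ of side $\ell$ centered at $x$.

Apply Lemma 3.3 on $B$ with $\eta'=\eta_\ell^{\rho_*,0}$ and
$$f=\|h\|-h+\sigma G_B1+2d-\psi^{\rho_*,0}.$$
By (A), outside an event of stretched-exponentially small probability, some $U\le T^{9/10}$ stabilizes $B$.

Suppose $u_T(x)>U(x)$. By Lemma 2.1(2), there is a self-avoiding path of $m=\lfloor\ell/3\rfloor$ sites, ending at $x$, along which moves occur in order before time $T$. By Lemma 4.1 we may assume that no site ever holds more than $CT$ particles, so only $CT$ clocks per site are relevant. Such a path then has probability at most $(CT^2)^m/m!\le e^{-m}$.

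A union bound over $x$ gives $q(\rho_*+\sigma,T^{-1/10};L,T)\to0$. Now apply Lemma 4.4. ∎

*Proof in case (B).* Let $v_*\le v_0$ be the infimum of the speed limits at densities greater than $\rho_*$, and suppose that $v_*>0$. Fix a large integer $m$. Then fix a speed limit $v\le\min\{v_0,v_*(1+\frac1{32m})\}$ at some $\rho_1>\rho_*$. For $(\ell,b)$ as in (B), set
$$\tau=\frac{1.9\,b}v,\qquad T=m\tau,\qquad L=m\ell,\qquad\sigma=\frac{3C_1T}{L^2},\qquad\rho=\rho_*+\sigma.$$
All limits are as $\ell\to\infty$ with $m$ fixed. Note that $\sigma\to0$. For $m$ large, $\sigma G_B1\le0.01b$ on cubes $B$ of side $\ell$.

Run the dynamics in $V=\Lambda_{2L}$ from a $(\rho,T^{3/4})$-light state with witness $h$. Put $\zeta_i=h-Z_V(u_{i\tau})$, so that the counts at time $i\tau$ are at most $\rho+\Delta(u_{i\tau}+\zeta_i)$. Call $i$ *regular* if
$$u_{i\tau}\le vi\tau+0.01b\quad\text{and}\quad\|\zeta_i\|\le0.01b.$$
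By Lemmata 3.1 and 4.2, all $i\le m$ are regular with probability $1-o(1)$.

Let $B$ be a cube of side $\ell$ with $\bar B\subset V$. Let $D_B\subset B$ be the corresponding translate of $\ell D$, and let $D'_B$ be the concentric ball of half the radius. Say that $B$ is *delayed at $j$* if $u_{j\tau}\le vj\tau-0.3b$ on $D_B$.

*Delays occur.* Condition on the past at a regular time $i\tau$. Apply Lemma 3.3 on $B$ with $\eta'=\eta_\ell^{\rho_*,2b}$ and
$$f=vi\tau+0.03b-u_{i\tau}-\zeta_i+\sigma G_B1+2b-\psi^{\rho_*,2b}\ge0.$$
By (B), with conditional probability at least $c_0/2$ there is a total odometer $U\ge u_{i\tau}$ that stabilizes $B$, with
$$U\ge vi\tau+2b\ \text{ on }\partial B,\qquad U\le vi\tau+1.6b\ \text{ on }D_B.$$
If $i+1$ is regular, then $u_{(i+1)\tau}\le U$ on $\partial B$. By Lemma 2.1(2), $B$ is then delayed at $i+1$. Hence $B$ is delayed at some $j\le m$, except with probability $(1-c_0/2)^m+o(1)$.

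*Delays persist.* Suppose that $B$ is delayed at a regular $j<m$. Take a bump $0\le\beta\le1$ that is supported in $D_B$, equals 1 on $D_B'$, and has $|\Delta\beta|\le C/\ell^2$. Put
$$h'=u_{j\tau}+\zeta_j-vj\tau-0.02b+0.3b\beta\le0.$$
Since $b=o(\ell^2)$, the counts at time $j\tau$ are at most $\rho_1+\Delta h'$. Apply Lemma 4.2 on $V$ for the remaining time. With probability $1-o(1)$ it gives $u_T\le vT-b/4$ on $D_B'$. If $j=m$, this bound is immediate.

We can cover $\Lambda_L$ by $Cm^d$ of the balls $D'_B$. Since $b/4\ge vT/(8m)$, for large $\ell$ we get
$$q\Big(\rho,\,v\big(1-\tfrac1{8m}\big);L,T\Big)\le\delta:=2Cm^d(1-c_0/2)^m.$$
For $m$ large, the loss $C\delta^{1/(100d)}$ in Lemma 4.4 is less than $v_*/(32m)$. We obtain a speed limit smaller than $v_*$ at the density $\rho_*+\sigma/3$, a contradiction. ∎

## 5. Ergodic starting configurations

*Proof of Theorem 1.1.* By Propositions 3.5 and 4.5, $v=\epsilon/3$ is a speed limit at some $\rho_1\in(\mu_c,2)$. Let $\eta$ be ergodic with density $\rho<\rho_1$. We show that for the dynamics in $\Lambda_N$,
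$$\sup_N\mathbb P(u_T(0)>\epsilon T)\to0\quad\text{as }T\to\infty.\tag{5.1}$$

Suppose first that $\eta\le2$. Let $L=\sqrt{v_0T/(\rho_1-\rho)}$ and $\psi=G_{\Lambda_L}(\eta-\rho)$. We claim that $\|\psi\|=o(L^2)$ in probability. Write $A_n=\frac1n\sum_{k<n}(I+\Delta)^k$. Replacing $\eta-\rho$ by $A_n(\eta-\rho)$ changes $\psi$ by at most $Cn$, and $\mathbb E|A_n(\eta-\rho)(0)|\to0$ by the mean ergodic theorem. So $\mathbb E|\psi(x)|=o(L^2)$ uniformly in $x$, and (2.1) gives the claim.

Now put
$$h=-\psi-\|\psi\|-(\rho_1-\rho)|x|^2.$$
Then $\eta=\rho_1+\Delta h$ on $\Lambda_L$ and $-CT\le h\le0$. On $\partial\Lambda_L$ we have $h\le-v_0T$, and by Lemma 4.1 also $u_T\le v_0T$ with high probability. Lemma 4.2 then gives $u_T(0)\le vT+1+2\|\psi\|\le2vT$ with high probability.

For general $\eta$, move every site holding more than two particles, in parallel rounds. Let $R$ be the limiting odometer. Each round conserves density, and a site that has moved keeps at least two particles. So $\mathbb P(R(0)\ge1)\le\rho/2<1$. If $R$ is infinite somewhere then a.s. it is infinite everywhere, so ergodicity gives $R<\infty$. The configuration $\eta+X(R)\le2$ is ergodic, has density at most $\rho$, and is independent of the unused instructions. Lemma 2.1(3) and the bounded case now give (5.1).

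Let $J_T$ be the number of particles that jump from the origin by time $T$ in the true model. The process on $\mathbb Z^d$ is the limit of its finite truncations [17, 18]. So Lemma 2.1(3) and (5.1) give $\mathbb P(J_T>\epsilon T)\to0$.

The variables $J_T/T$, $T\ge1$, are uniformly integrable. For the SSM this follows from the clock at the origin. For ARW, compare with independent walks as in Lemma 4.1. The particles of $\eta\wedge n$ contribute a family bounded in $L^2$, and the rest contribute mean at most $(1+\lambda)\mathbb E(\eta(0)-n)^+$. Since $\mathbb EJ_T\ge\int_0^Ta_s\,ds$, the activity is at most $\epsilon$. ∎

## 6. Dips and peaks

It remains to prove Propositions 3.5 and 3.6. The clocks play no further role.

### 6.1. Arbitrary boundary values

The next lemma says that dips and peaks relative to any harmonic function are controlled by $p^\pm$.

**Lemma 6.1.** *Let $M$ be large, and let $B$ be a cube of side $\ell\le M^{100}$. Let $\eta=\rho+\Delta h_0$ on $B$, with bits of law $\nu$. Let $g:\partial B\to\mathbb R$. Assume that $\|h_0\|,\|g\|\le M$ and $M^{3/4}\le a\le M$.*

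**(a)** *The* dip event *is that some $U$ stabilizes $B$, with $h_0+U\ge g$ on $\partial B$ and $h_0+U\le\mathsf H_Bg-a$ somewhere in $B$. Its probability is at most*
$$C(M/a)\big(p^-(\rho,\ell,a/2)+\kappa(M)\big).$$

**(b)** *Let $U$ be the least odometer that stabilizes $B$ and has $h_0+U\ge g$ on $\partial B$. The* peak event *is that $h_0+U\ge\mathsf H_Bg+a$ somewhere in $B$. If $h_0\le\mathsf H_Bg+a/4$ on $\bar B$, its probability is at most $p^+(\rho,\ell,a/2)+C\kappa(M)$.*

*Proof.* For (b), apply Lemma 3.3 with $\eta'=\eta_\ell^{\rho,0}$ and $f=\mathsf H_Bg+a/4-h_0+2d-\psi^{\rho,0}$.

For (a), we may replace $g$ by $g\vee h_0$. The depth $\max_B(\mathsf H_Bg-h_0-U)$ lies in $[b,1.2b)$ for one of at most $CM/a$ values $b=1.2^ia\le2M$. Fix $b$. Then $U$ dominates the deterministic odometer
$$\phi=\big\lfloor(\mathsf H_Bg-h_0-1.2b\,1_B)^+\big\rfloor\quad\text{on }\bar B.$$
Let $\eta_1=\eta+X(\phi)$. After $\phi$, the bits have law $\nu$ and are independent of $\eta_1$. Let $u_1\le U-\phi$ be the stabilizing odometer of this state in $B$.

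Outside an event of probability $\kappa(M)$, (2.2) and Lemma 3.1 give
$$\psi_1:=G_B(\eta_1-\rho)=\mathsf H_Bg-h_0-\phi+O(M^{3/5}).$$
Thus $-CM\le\psi_1\le1.3b$, and our event implies $\min_B(u_1-\psi_1)\le-0.9b$.

Condition on $\eta_1$. Convert $\eta_\ell^{\rho,1.4b}$ to $\eta_1$ by Lemma 3.3, with $f=\psi^{\rho,1.4b}-\psi_1\ge0$. This gives a coupling in which $u_\ell^{\rho,1.4b}\le1.5b+u_1-\psi_1$, except with probability $C\kappa(M)$. So the event for this $b$ has probability at most $p^-(\rho,\ell,0.7b)+C\kappa(M)$. ∎

We use the lemma as follows. Let $B\subset V$ and $h=h_0+u_V$. If $h\ge g$ on $\partial B$ and the dip event fails, then $h>\mathsf H_Bg-a$ on $B$. If $h\le g$ on $\partial B$ and the peak event fails, then $h<\mathsf H_Bg+a$ on $B$, by Lemma 2.1(1). Both events depend only on the instructions and bits in $\bar B$.

### 6.2. Renormalizing the tails

**Lemma 6.2.** *There are constants $K$ and $C_0$ with the following property. Let $L$ be a large scale, $\alpha\in\{\frac1{10},\frac1{20}\}$, $H\ge1$ and $b_0\ge L^{1/5}$. Fix a sign, and suppose that*
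$$p^\pm(\rho,L,b)\le\exp\big(-(b/H)^\alpha\big)\quad\text{for all }b\ge b_0.$$
*Then for all $a\ge C_0b_0$,*
$$p^\pm(\rho,KL,a)\le C_0\exp\Big(-\big(a/(K^{1/8}H)\big)^\alpha\Big).\tag{6.1}$$
*For the minus sign, the same bound holds for $p^-(\rho+400b_0/L^2,KL,a)$, for all $a\ge40b_0$.*

*Proof.* We first show that a large deviation at scale $KL$ forces deviations of comparable total size at scale $L$.

Let $V$ have side $KL$. Cover it by the subcubes of side $L$ on the grid of spacing $L/2$, which we call blocks. Each $x\in V$ lies in a block $B$ such that $\partial B\cap V$ is at distance at least $L/4$ from $x$. Also partition $V$ into cells of side $L/K^{10}$.

Let $w\le K^3a$ be a function that vanishes off $V$. Put $\delta=a/K^3$ and $\theta=\max(\delta,2b_0)$. On each cell, let $W$ be the least nonnegative multiple of $\delta$ that dominates $w$, and let $W=0$ off $V$. Let $a_B$ be $\max_B(w-\mathsf H_BW)$, rounded down to a multiple of $\delta$. Call $B$ *bad* if $a_B\ge\theta$, and let $S$ be the sum of $a_B$ over bad blocks. We claim that
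$$w\le\frac{200\,\theta}{L^2}G_V1+8\theta+CS\log K.\tag{6.2}$$

To prove this, put
$$F=\frac{200}{L^2}\,G_V\Big(\theta+\sum_{B\text{ bad}}a_B1_B\Big).$$
By (2.1), $F$ varies by at most $\delta$ on a cell when $K$ is large. Suppose that $m=\max(w-F)$ is positive and is attained at $x$. Then $W\le F+m+2\delta$ on $V$.

Take the block $B$ of $x$. Let $r$ be the probability that a random walk from $x$ leaves $B$ through $\partial V$, and write $A=\theta\vee a_B$. Then
$$F(x)+m=w(x)\le\mathsf H_BF(x)+(1-r)m+4A.$$
Also $G_B1(x)\ge(1-r)L^2/16$, so $F(x)-\mathsf H_BF(x)\ge12(1-r)A$. Therefore $rm+12(1-r)A\le4A$, which forces $r\ge\frac12$ and $m\le8A$. Together with (2.1), this proves (6.2).

For dips, let $\sigma$ be $0$ or $400b_0/L^2$. Take $\eta=\eta_{KL}^{\rho+\sigma,2a}$, $h_0=-G_V(\eta-\rho)$ and $w=-(h_0+u_V)$. Then $w\le K^3a$. On the event $\min u_V\le a$ we have $\max(w-\sigma G_V1)\ge a-2d$.

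For peaks, take $\eta=\eta_{KL}^{\rho,0}$, the same formula for $h_0$, and $w=h_0+u_V$. Consider the event $\max u_V\in[a,2a)$.

Take $C_0\ge2K^3$. In each case (6.2) gives $S\ge a/(C\log K)$. Some family of bad blocks with disjoint closures carries at least $3^{-d}S$. For $K$ large, this family satisfies $\sum a_B/2\ge a/K^{1/8}$.

Each block of the family has the dip event for $(g,a)=(-W,a_B)$, or respectively the peak event for $(W,a_B)$. The number of possibilities for $W$, the family and the values $a_B$ is bounded in terms of $K$. For each possibility the events are independent, and by Lemma 6.1 each has probability at most $C_K\exp(-(a_B/2H)^\alpha)$. Since $\sum t_i^\alpha\ge(\sum t_i)^\alpha$, we get the right side of (6.1).

Finally, for dips take the supremum over larger $a$. For peaks, sum over the values $2^ia$. ∎

**Corollary 6.3.** *There is $t_1\ge1$ with the following property. Let $L$ be a large scale and $b_0\ge L^{1/5}$. If*
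$$p^-(\rho,L,b)\le\exp\big(-(t_1b/b_0)^{1/20}\big)\quad\text{for all }b\ge b_0,$$
*then $\rho_*\le\rho+500b_0/L^2$.*

*Proof.* Choose $t_1$ with $(K^{1/160}-1)t_1^{1/20}\ge\log C_0$. Apply the last part of Lemma 6.2 with $H=b_0/t_1$. It shows that the hypothesis holds again with $(\rho,L,b_0)$ replaced by $(\rho+400b_0/L^2,KL,K^{1/4}b_0)$. Iterate. The densities converge to an overloaded density that is at most $\rho+500b_0/L^2$. ∎

### 6.3. Proof of Proposition 3.5

Let $\rho$ be overloaded. Then $\rho\ge0$. Otherwise, for $\eta=0$, $h_0=\rho_LG_B1$ and $g=0$, the odometer $U=0$ would always produce a dip of depth $cL^2$, contrary to Lemma 6.1(a).

Let $\sigma>0$, and let $\eta$ be i.i.d. Poisson with mean $\rho+3\sigma$. We show that a large active droplet grows forever. Put $\Phi_R(x)=\sigma(R^2-|x|^2)$.

**Claim.** *Almost surely, for all large integers $R$, every odometer $U\ge\Phi_R$ that stabilizes $\mathbb Z^d$ satisfies $U\ge\Phi_{R+1}$.*

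Fix $|x|\le R+1$ and a scale $\ell\in[R^{4/5},KR^{4/5})$. By Borel–Cantelli, it suffices to show that a failure at $x$ has stretched-exponentially small probability.

Suppose first that $|x|\le R-2d\ell$. Let $B$ have side $\ell$ and center $x$, and let $h_0=-G_B(\eta-\rho_\ell)$. By Bernstein's inequality, we may assume that $\|h_0\|\le R^2$ and $h_0(x)\le-2\sigma G_B1(x)$.

Apply Lemma 3.2 with $M=R^2$. Its odometer is at most $CR^{6/5}$, while $U\ge\sigma R\ell$ on $\bar B$. So we can subtract it from $U$, and the bits then have law $\nu$. Since $\mathsf H_B\Phi_R=\Phi_R-\sigma G_B1$, the inequality $U(x)<\Phi_{R+1}(x)$ produces a dip of depth $c\ell^2$ for $g=\Phi_R-CR^{6/5}$. Lemma 6.1(a), at density $\rho_\ell$, gives the required bound.

Suppose next that $|x|>R-2d\ell$. Let $B$ have side $100d\ell$ and center $x$. With probability at least $c$, a walk from $x$ leaves $B$ at a point where $\Phi_R\le-\sigma R\ell$. Hence
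$$\mathsf H_B(\Phi_R^+)(x)\ge\Phi_R(x)+cR\ell-C\ell^2.$$
Now $U$ dominates $\phi=\lceil\Phi_R^+\rceil1_{\partial B}$. Since $\eta\ge0$, on $B$ it also dominates the stabilizing odometer of $X(\phi)$. By Lemmata 3.1 and 3.4, outside an event of probability $C\kappa(R\ell)$,
$$U(x)\ge\mathsf H_B\phi(x)-C\ell^2-C(R\ell)^{3/5}\ge\Phi_{R+1}(x).$$
This proves the claim.

Suppose that $\eta$ fixates a.s. By absolute continuity, so does $\eta+n1_{\Lambda_n}$ for every $n$. Its odometer $U$ is finite, stabilizes $\mathbb Z^d$ for $\eta$, and is at least $n-1$ on $\Lambda_n$. For $n$ large, the claim gives $U\ge\Phi_R$ for all large $R$, which is impossible. So $\mu_c\le\rho+3\sigma$. ∎

## 7. Proof of the barrier estimate

For a scale $L$, let $H(L)$ be the least integer $H\ge L^{1/4}$ such that, for both signs,
$$p^\pm(\rho_*,L,a)\le\exp\big(-(a/H)^{1/10}\big)\quad\text{for all }a\ge H.$$
It is finite by (3.1). If $H(L)/L^{1/4}$ is bounded, then (A) holds. Otherwise we work at the scales where this ratio sets a record.

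### 7.1. Compactness

**Lemma 7.1.** *Let $L_n\to\infty$ be scales, and suppose that $H(L_n/K^j)\le K^{-j/4}H_n$ whenever $1\le K^j\le L_n$. Let $\eta_n=\eta_{L_n}^{\rho_*-\sigma_n,b_n}$, where $b_n$ and $\sigma_nL_n^2$ lie in $[0,CH_n]$. On the cube $V$ of side $L_n$, put*
$$h_n=u_V-G_V(\eta_n-\rho_*).$$
*Then the functions $h_n(L_n\,\cdot)/H_n$, interpolated from $V$, are tight in $C([0,1]^d)$.*

*Proof.* We drop the index $n$. Write $h_0=-G_V(\eta-\rho_*)$, so that $h\ge h_0\ge-CH$. Apply Lemma 6.1(b) with $B=V$ and $g=CH$. It shows that $\|h\|\le tH$ with probability close to 1 when $t$ is large. Fix such a $t$.

Put
$$\ell_j=L/K^j,\qquad r_j=\ell_j/j^2,\qquad a_j=H/j^2.$$
Consider the levels $j\ge j_0$ with $r_j\ge1$. At level $j$, use blocks $B$ of side $\ell_j$ as in Lemma 6.2, and cells of side $\lceil r_{j+1}\rceil$. Consider boundary data $g$ that vanish on $\partial V$ and are constant on each cell, with values in $a_j\mathbb Z\cap[-2tH,2tH]$. There are at most $\exp(C_tj^{2d+1})$ pairs $(B,g)$.

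For peaks we need only data with $g\ge h_0$. These satisfy
$$\mathsf H_Bg\ge h_0-\sigma G_B1-4d\ge h_0-a_j/4.$$
So by Lemma 6.1, each dip or peak event of size $a_j$ has probability at most
$$C_tj^2\Big(\exp\big(-(K^{j/4}/2j^2)^{1/10}\big)+\kappa(H)\Big).$$
We have $j\le\log L$ and $H\ge L^{1/4}$. Hence, for $j_0$ and $n$ large, with probability close to 1 none of these events occurs.

On that event, let $\mathrm{osc}(r)$ be the maximum of $|h(x)-h(y)|$ over $x,y\in V$ with $|x-y|_\infty\le r$. Take such a pair with $r=r_j$, and let $B$ be the block of $x$. Let $g^-\le h\le g^+$ be the tightest admissible data on $\partial B$. Then $g^+-g^-\le\mathrm{osc}(r_{j+1})+2a_j$, and
$$\mathsf H_Bg^--a_j\le h\le\mathsf H_Bg^++a_j\quad\text{on }B.$$
The harmonic extensions have gradient at most $CtH/\ell_j$ near $x$. For faces of $B$ that lie on $\partial V$, this follows by odd reflection. Therefore $\mathrm{osc}(r_j)\le\mathrm{osc}(r_{j+1})+C_ta_j$. Since $\mathrm{osc}(r)=0$ for $r<1$, summing gives $\mathrm{osc}(r_{j_0})\le C_tH/j_0$. ∎

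### 7.2. Proof of Proposition 3.6

Assume that $H(L)/L^{1/4}$ is unbounded. Let $L_n$ be its record scales, and let $H_n=H(L_n)$. For each fixed $j\ge0$, Lemma 7.1 applies at the scales $L_n/K^j$.

Suppose that for some $j\ge0$ and $\epsilon>0$, with $\ell_n=L_n/K^j$, the sequence $p^-(\rho_*,\ell_n,\epsilon H_n)$ does not tend to zero. Along a subsequence there are $b_n\ge\epsilon H_n$ with
$$\mathbb P\big(\min u_{\ell_n}^{\rho_*,2b_n}\le b_n\big)\ge c.$$
By the definition of $H$, we have $b_n\le CH_n$.

We also have $b_n=o(\ell_n^2)$. Otherwise choose an overloaded density close enough to $\rho_*$. Along a subsequence, the event above would be a dip of depth $b_n/2$ at the densities $\rho_{\ell_n}$, and its probability would tend to zero by Lemma 6.1(a).

By Lemma 7.1 the odometer is equicontinuous in probability. So it is at most $\frac32b_n$ on some fixed macroscopic ball, with probability bounded below along a further subsequence. This is (B).

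It remains to rule out the alternative, namely
$$p^-(\rho_*,L_n/K^j,\epsilon H_n)\to0\quad\text{for all }j\ge0\text{ and }\epsilon>0.\tag{7.1}$$
We show that (7.1) makes the peaks vanish too, along a subsequence. This will contradict the minimality of $H_n$. Write $L=L_n$ and $H=H_n$.

*Step 1: slightly below $\rho_*$, the interface sticks at an interior point.* Fix $\epsilon>0$. Put $b_0=\epsilon H$ and $\sigma=600b_0/L^2$. Let $E_b$ be the event $\min u_L^{\rho_*-\sigma,2b}\le b$. Choose a constant $C_2\ge1$, independent of $\epsilon$, with $\sigma G_V1\le C_2b_0/4$.

For $b\ge C_2b_0$, the event $E_b$ gives a dip of depth $b/2$ at density $\rho_*$. So for large $n$ and all such $b$,
$$\mathbb P(E_b)\le C\big(p^-(\rho_*,L,b/4)+\kappa(b)\big)\le\exp\big(-(t_1b/b_0)^{1/20}\big).$$
The second inequality holds for large $b/H$ because $\frac1{10}>\frac1{20}$, and for bounded $b/H$ by (7.1).

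Let $\delta_0=\exp(-(t_1C_2)^{1/20})$. If $\mathbb P(E_b)\le\delta_0$ for all $b\in[b_0,C_2b_0]$, then Corollary 6.3 gives $\rho_*\le\rho_*-\sigma/6$, which is absurd. So $\mathbb P(E_b)>\delta_0$ for some such $b$. The constant $\delta_0$ does not depend on $\epsilon$.

For this $b$, let $h$ be the final height relative to $\rho_*$, as in Lemma 7.1. By (7.1) and Lemma 6.1(a), $h\ge-b/2$ with probability $1-o(1)$. At a site $x$ where the odometer is at most $b$, we have $h(x)\le-b+\sigma G_V1(x)+2d$. Together these force $G_V1(x)\ge L^2/2000$. By (2.1), $x$ is at distance at least $cL$ from $\partial V$, with $c$ independent of $\epsilon$.

*Step 2: the interface is flat with probability bounded below.* Let $\epsilon=\epsilon_n\to0$ slowly enough that Step 1 remains valid. By Lemma 7.1, along a subsequence $h(L\,\cdot)/H$ converges in law to a continuous function $\bar h$. The initial height is $o(H)$, so $\bar h\ge0$. By Step 1, $\bar h$ has a zero in $(0,1)^d$ with probability at least $\delta_0$.

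Let $Q\subset(0,1)^d$ be a closed cube of side $K^{-j}$, let $g$ be a polynomial, and let $\gamma>0$. Discrete harmonic extensions converge to the continuum extension $\mathsf H_Qg$. So by (7.1) and Lemma 6.1(a), the event
$$\{\bar h>g\text{ on }\partial Q,\ \ \bar h<\mathsf H_Qg-\gamma\text{ somewhere in }Q\}$$
has probability zero. Take countable dense families of $Q$, $g$ and $\gamma$. We get that a.s. $\bar h\ge\mathsf H_Q\bar h$ for every such cube.

If $\bar h(x)=0$ at an interior point, then $\bar h$ vanishes on the boundary of every small such cube around $x$. These boundaries cover a punctured neighborhood of $x$. So the zero set is open and closed in $(0,1)^d$, and $\mathbb P(\bar h\equiv0)\ge\delta_0$.

The potentials of $\eta_L^{\rho_*,0}$ and $\eta_L^{\rho_*-\sigma,2b}$, both taken relative to $\rho_*$, differ by $o(H)$. Converting the first to the second by Lemma 3.3 gives
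$$\limsup_n\,p^+(\rho_*,L,\gamma H)\le1-\delta_0\quad\text{for every }\gamma>0.\tag{7.2}$$

*Step 3: the interface is flat with high probability.* Fix $\gamma>0$ and an integer $m$. Stabilize $\eta=\eta_L^{\rho_*,0}$ by legal moves. For $i<m$, stop when the odometer $u$ first reaches the value $A_i=\lceil2i\gamma H\rceil$. By Lemma 3.1 we may assume that $\|Z_V(u)\|=o(H)$.

Apply Lemma 3.3 to the current state, with $\eta'=\eta$ and
$$f=A_i+\|Z_V(u)\|-u+Z_V(u).$$
The final odometer is at most $A_i+o(H)+u'$, where $u'$ is a fresh copy of $u_L^{\rho_*,0}$. By (7.2), the conditional probability of reaching $A_{i+1}$ is at most $1-\delta_0+o(1)$. Hence $\limsup_np^+(\rho_*,L,3m\gamma H)\le(1-\delta_0)^m$. Since $m$ and $\gamma$ are arbitrary,
$$p^+(\rho_*,L,\gamma H)\to0\quad\text{for every }\gamma>0.\tag{7.3}$$

*Step 4: the contradiction.* Since $L$ is a record scale, Lemma 6.2 applies at scale $L/K$ with both of its parameters $H$ and $b_0$ equal to $K^{-1/4}H_n$. For a constant $C_3$ and all $a\ge C_3H$, it gives
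$$p^\pm(\rho_*,L,a)\le C_0\exp\big(-(K^{1/8}a/H)^{1/10}\big)\le\exp\big(-(2a/H)^{1/10}\big).$$
For $H/2\le a\le C_3H$, the final bound holds for large $n$ by (7.1) and (7.3). Also $H/2\ge L^{1/4}$ for large $n$. Therefore $H(L_n)\le\lceil H_n/2\rceil$, a contradiction. So (7.1) is false, and (B) holds. ∎
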